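\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,slashed}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Y}{\mathrm{Y}}
\newcommand{\SU}{\mathbf{SU}}
\newcommand{\dirac}{\slashed{\mathrm{D}}{}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}

\title[Singular critical points of the Standard Model]{Singular critical points of the Standard Model on four-dimensional spacetimes}
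\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classical Standard Model is known to have global solutions for small initial data, and its bosonic sector has them for data of any size. We prove that the full model forms singularities in finite time. This holds for the physical gauge group with its three chiral generations of quarks and leptons, for all gauge couplings, all Yukawa couplings and every Higgs potential.

On a Robertson--Walker spacetime, any smooth solution can be changed inside an arbitrarily small ball of its initial slice so that it develops an isolated point singularity. On Minkowski and de Sitter space we give a solution in closed form which is real analytic except at one point. The Minkowski solution has a continuum of weak continuations, in some of which baryon and lepton number jump by equal amounts.
\end{abstract}

\maketitle
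\tableofcontents

\section{Introduction}

Viewed as a classical field theory, the Standard Model is a system of hyperbolic equations for a connection, a Higgs field and a twisted spinor. The basic question about its dynamics is whether smooth initial data give smooth solutions for all time. Without the spinor the answer on Minkowski space is yes, by the theorem of Eardley and Moncrief \cite{EM}. With the spinor the energy has no sign, and the general existence theorems assume small data. This includes the theorem of Branding and Sobak \cite{BS} on spacetimes of expanding type, which is the starting point of this article.

We show that the answer for the full model is no. We do not choose the gauge group or the representations to suit the construction, and we do not tune any parameter. The singularity occurs in the model with the observed particle content, whatever the values of its coupling constants.

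\subsection{Setting}

We use the geometric formulation of \cite{BS,Ham}. Let $(M,h)$ be a four-dimensional globally hyperbolic spin spacetime, written as $M=\R\times\Sigma$ with $h=-N^2\dd t^2+g_t$. Let $P\to M$ be a principal bundle with structure group
\[
G=(\SU(3)\times\SU(2)\times\mathbf U(1))/\mathbb Z_6 .
\]
The Lie algebra $\g$ carries an arbitrary $\mathrm{Ad}$-invariant inner product, which amounts to a choice of the three gauge couplings. With hypercharges normalized to be integers, the Higgs representation $\rho$ is $W=(\mathbf 1,\mathbf 2)_3$, and the fermion representation $\chi$ is $V=V_+\oplus V_-$, where
\[
V_+=\big[(\mathbf 3,\mathbf 2)_1\oplus(\mathbf 1,\mathbf 2)_{-3}\big]\otimes\C^3,\qquad
V_-=\big[(\mathbf 3,\mathbf 1)_4\oplus(\mathbf 3,\mathbf 1)_{-2}\oplus(\mathbf 1,\mathbf 1)_{-6}\big]\otimes\C^3 .
\]
The factor $\C^3$ counts generations. The colour triplets are the quarks and the other summands are the leptons.

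The unknowns are a connection $\omega$, a section $\Phi$ of $P\times_\rho W$, and a spinor $\Psi$ whose part of chirality $\pm$ is twisted by $P\times_\chi V_\pm$. The Euler--Lagrange equations are \cite[Theorem 3.2]{BS}
\begin{subequations}\label{eq:SM}
\begin{align}
\dd_\omega^*F_\omega+\Re\langle\nabla_\omega\Phi\otimes\rho_*\Phi\rangle-\tfrac12\Im\langle\mathrm{Id}\cdot\Psi\otimes\chi_*\Psi\rangle&=0,\label{eq:YM}\\
\Box_\omega\Phi-\tfrac12\operatorname{grad}U_\Phi-\langle\Psi,i\Y^-\Psi\rangle&=0,\label{eq:H}\\
\dirac_\omega\Psi+\Y_\Phi\Psi&=0.\label{eq:D}
\end{align}
\end{subequations}
Here $\Y:W\to\mathfrak u(V)$ is any Yukawa map, that is, any real-linear equivariant map with $\Y_wV_\pm\subset V_\mp$. The last term of \eqref{eq:H} is characterized by $2\Re\langle w,\langle\Psi,i\Y^-\Psi\rangle\rangle=\langle\Psi,i\Y_w\Psi\rangle$. The potential $U$ is any smooth $G$-invariant function on the Higgs field bundle, for instance the Mexican hat potential or the conformal potential.

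We call a solution of \eqref{eq:SM} a \emph{triplet}. The inner product on $\g$, the map $\Y$ and the function $U$ are fixed throughout and subject to no further condition. We write $\Vert\Psi\Vert$ for the positive pointwise norm defined by the unit normal of the slices. The \emph{baryon number} $\mathcal B$ of a subset of a slice is one third of the integral of $\Vert\Psi_{\rm quarks}\Vert^2$ over it. The \emph{lepton number} $\mathcal L$ is the integral of $\Vert\Psi_{\rm leptons}\Vert^2$.

\subsection{Main results}

The main theorem says that a singularity can be placed inside any given solution, for example the Higgs vacuum.

\begin{thm}\label{thm:main}
Let $(\omega^\circ,\Phi^\circ,\Psi^\circ)$ be a smooth triplet on $[0,T^\circ]\times\Sigma$. Suppose that $h$ is conformally flat near a point $p_0\in\{0\}\times\Sigma$, and let $O$ be any neighbourhood of $p_0$ in $\Sigma$. Then there are a time $T\in(0,T^\circ]$, a point $p\in(0,T)\times O$ and a smooth triplet $(\omega,\Phi,\Psi)$ on $([0,T]\times\Sigma)\setminus\{p\}$ with the following properties.
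\begin{enumerate}
\item It equals $(\omega^\circ,\Phi^\circ,\Psi^\circ)$ outside $[0,T]\times O$.
\item Along a regular timelike curve $\gamma$ with $\gamma(0)=p$,
\begin{equation}\label{eq:rates}
|F_\omega|^2(\gamma(\tau))\asymp\tau^{-8},\qquad\Vert\Psi\Vert(\gamma(\tau))\asymp|\tau|^{-3}\qquad\text{as }\tau\to0 .
\end{equation}
\end{enumerate}
In particular, its initial data are smooth and satisfy the constraint, and no smooth triplet on $[0,t(p)]\times\Sigma$ has these data.
\end{thm}

The hypothesis on $h$ holds at every point of every Robertson--Walker spacetime. The scalar $|F_\omega|^2$ is invariant under gauge and Lorentz transformations, so the singularity cannot be transformed away. Its local model is explicit.

\begin{thm}\label{thm:explicit}
Let $(M,h)$ be Minkowski or de Sitter space, let $P$ be trivial, and let $p\in M$. There is a real analytic triplet $(\omega,0,\Psi)$ on $M\setminus\{p\}$ which satisfies \eqref{eq:rates}. It is given by \eqref{eq:ansatz} and \eqref{eq:explicit}.

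On Minkowski space, with $p=0$, there is a constant $n>0$ such that the ball $\{|x|<|t|\}$ has $\mathcal B=\mathcal L=n$ at every time $t\ne0$. Moreover,
\begin{equation}\label{eq:profile}
\mathbf 1_{\{|y|<1/|t|\}}\,\sgn(t)\,|t|^3\,\Psi(t,t^2y)\longrightarrow\Psi_{\rm st}(y)\quad\text{in }L^2(\R^3)\text{ as }t\to0,
\end{equation}
where $\Psi_{\rm st}$ is the spinor of a smooth static triplet.
\end{thm}

\begin{rem}
De Sitter space is of expanding type and has compact slices. Take $p$ in the future of the initial slice. Then Theorem \ref{thm:explicit} gives analytic data for which the conclusion of \cite[Theorem 1.1]{BS} fails. Thus the smallness assumption there cannot be dropped for the physical model, and the breakdown can occur arbitrarily late.
\end{rem}

The singularity also destroys uniqueness. We call $(\omega,0,\Psi)$ a \emph{weak solution} on Minkowski space if $|\omega|^2$, $|F_\omega|$ and $|\omega||F_\omega|$ are locally integrable, $\Psi\in L^\infty_tL^2_x$, and \eqref{eq:SM} holds in the sense of distributions. Here $F_\omega$ is also defined distributionally, and the norms are Euclidean.

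\begin{thm}\label{thm:weak}
The Minkowski solution of Theorem \ref{thm:explicit} is a weak solution on all of $\R^{1+3}$. Among the weak solutions which agree with it outside the causal future of $p=0$, there are
\begin{enumerate}
\item a continuum of gauge inequivalent ones which conserve $\mathcal B$ and $\mathcal L$;
\item for each $b\in\{-n\}\cup(0,\infty)$, one for which $\mathcal B$ and $\mathcal L$ both jump by $b$ at $t=0$.
\end{enumerate}
There is also a nonzero weak solution which vanishes identically for $t<0$.
\end{thm}

\begin{rem}
We do not treat spacetimes which are nowhere conformally flat, and we make no claim about stability of the singularity. The Higgs field of our solutions vanishes near $p$. As in \cite{BS}, spinors are classical commuting fields, and the results say nothing about the quantum theory. The proofs are unchanged if right-handed neutrinos or further generations are added.
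\end{rem}

The proofs rest on an invariant abelian sector of the model. The weights of two left-handed quarks, one right-handed quark and the right-handed electron add up to zero. These are the constituents $u,d,u,e$ of a hydrogen atom. They can be chosen so that no generator of $\g$ and no Yukawa coupling connects any two of them. For all gauge couplings there is then a direction in $\g$ for which their charges are $-1,-1,1,1$, and their currents can be made to point exactly in that direction. The resulting abelian system has a static solution built from three modes, and we use one generation for each mode. A conformal inversion moves timelike infinity of this solution to a finite point.

\subsection{Past and present}

We list the most closely related results in roughly chronological order.
\begin{enumerate}
\item Choquet-Bruhat and Christodoulou \cite{CBC} obtained small global solutions of the Yang--Mills--Higgs--Dirac system on Minkowski space by the conformal method.
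\item Large data global existence without fermions is due to Eardley and Moncrief \cite{EM}. For Yang--Mills fields on globally hyperbolic spacetimes it is due to Chru\'sciel and Shatah \cite{CS}.
\item For the Maxwell--Dirac system, Esteban, Georgiev and S\'er\'e \cite{EGS} found solitary waves in the massive case. Small data global results are in \cite{FST,GM,HIS}, and almost optimal local well-posedness is in \cite{DFS}.
\item Dong, LeFloch and Wyatt \cite{DLW} proved stability of the vacuum in an abelian Higgs model with a Dirac field.
\item Branding and Sobak \cite{BS} proved small data global existence for \eqref{eq:SM} with the conformal potential on spacetimes of expanding type.
\item Dong and Zhao \cite{DZ} recently proved blow-up for the cubic Dirac equation in three space dimensions. That equation is supercritical for its charge, while \eqref{eq:SM} is critical, and their cascade mechanism differs from ours.
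\end{enumerate}
We know of no earlier singular solution of the Standard Model arising from smooth data.

Several ingredients are borrowed. Producing blow-up by conformal inversion of a soliton is the classical device for the mass-critical Schr\"odinger equation \cite{Wein}, where Merle \cite{Mer} studied continuation past the singularity. Our spinors belong to the circle of zero modes found by Loss and Yau \cite{LY}. Their relation to $\mathbb S^3$ goes back to Erd\H os and Solovej \cite{ES}, and the frame in \S\ref{sec:frame} is the one used by Ross and Schroers \cite{RS}. Algebraic conditions which switch off a Yukawa source appear in \cite{CG,CH}. Our four weights are those of one of Weinberg's proton decay operators \cite{W79}.

\subsection{Organization}

Conventions are fixed in \S\ref{sec:conv}. The abelian sector is derived in \S\ref{sec:abelian} and solved in \S\ref{sec:static}. In \S\ref{sec:singular} we construct the singular solutions and prove Theorem \ref{thm:explicit}. In \S\ref{sec:gluing} we prove a gluing lemma for the constraint, and \S\ref{sec:proof} contains the proofs of Theorems \ref{thm:main} and \ref{thm:weak}.

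\section{Conventions and preliminaries}\label{sec:conv}

\subsection{Spin geometry}

We follow \cite[\S2]{BS}. The signature is $(-+++)$, and Hermitian products are antilinear in the first slot. In a spin frame over an orthonormal coframe $\vartheta^\mu$, a spinor is a pair $(\psi_+,\psi_-)\in\C^2\oplus\C^2$. Its current $j(\psi)=\langle e_\mu\cdot\psi,\psi\rangle\vartheta^\mu$ is the sum of the two chiral currents
\begin{equation}\label{eq:j}
j(\psi_\pm)=|\psi_\pm|^2\,\vartheta^0\pm(\psi_\pm^\dagger\sigma_a\psi_\pm)\,\vartheta^a ,
\end{equation}
where $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. For a real one-form $A$, let $\dirac_A$ be the Dirac operator twisted by $\dd+iA$. On Minkowski space, $\dirac_A\psi_\pm=0$ reads
\begin{equation}\label{eq:weyl}
(\partial_t+iA_0)\psi_\pm\mp\sigma_a(\partial_a+iA_a)\psi_\pm=0 .
\end{equation}

Charge conjugation $\psi^c=i\sigma_2\bar\psi$ is a parallel antilinear isomorphism from negative to positive chirality. Since $\sigma_2\bar\sigma_a=-\sigma_a\sigma_2$, we have
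\begin{equation}\label{eq:conj}
j(\psi^c)=j(\psi),\qquad \dirac_A\psi=0\iff\dirac_{-A}\psi^c=0 .
\end{equation}

\subsection{Conformal changes}

For a real one-form $A$ and three spinors $\psi_k$ of negative chirality, consider the system
\begin{equation}\label{eq:red}
\dirac_A\psi_k=0\quad(k=1,2,3),\qquad \dd^*\dd A=\sum_{k=1}^3\kappa_k\,j(\psi_k),\qquad \kappa=(\tfrac32,\tfrac32,-12).
\end{equation}
It is conformally invariant: if $(A,\psi_k)$ solves it for $h$, then $(A,\Lambda^{-3/2}\psi_k)$ solves it for $\Lambda^2h$. This is the usual covariance of the Dirac and Maxwell operators, see \cite[Proposition 3.7]{BS}.

We need this in matrix form. Identify a point $(s,y)$ of Minkowski space with the Hermitian matrix $Y=s+y\cdot\sigma$.

\begin{lem}\label{lem:conf}
Let $Y$ be a map from a spacetime with a spin frame to Minkowski space such that
\begin{equation}\label{eq:dY}
\dd Y=S^{-1}(\vartheta^0+\sigma_a\vartheta^a)(S^\dagger)^{-1},
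\end{equation}
where $S$ is an invertible matrix function with real determinant. If $(A,\psi_k)$ solves \eqref{eq:red} on Minkowski space, then $\big(Y^*A,\ (\det S)^{-2}S\,\psi_k\circ Y\big)$ solves \eqref{eq:red} in the given frame.
\end{lem}

\begin{proof}
Locally write $S=c\,|\det S|^{1/2}K^{-1}$, with $K\in\mathbf{SL}(2,\C)$ and a constant phase $c$. By \eqref{eq:dY}, the metric is $|\det S|^2$ times the pullback of the Minkowski metric. The two orthonormal frames differ by the Lorentz transformation $v\mapsto KvK^\dagger$ of Hermitian matrices. The current vector of a spinor $\psi$ of negative chirality corresponds to the matrix $2\psi\psi^\dagger$, so this transformation acts on $\psi$ by $K$. The transformed spinors are therefore $|\det S|^{-3/2}K^{-1}\psi_k\circ Y$. Constant phases do not affect \eqref{eq:red}.
\end{proof}

\subsection{The Cauchy problem}

Let $\nu$ be the future unit normal of $\{0\}\times\Sigma$. Initial data consist of a connection $\alpha$ on the slice and the fields $E=F_\omega(\nu,\cdot)$, $\Phi$, $\dot\Phi=\nabla_\nu\Phi$ and $\Psi$. The normal component of \eqref{eq:YM} is the constraint
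\begin{equation}\label{eq:gauss}
\operatorname{div}_\alpha E+\Re\langle\dot\Phi,\rho_*\Phi\rangle=\mu(\Psi),\qquad
\langle\mu(\Psi),\zeta\rangle=\tfrac12\Im\langle\nu\cdot\Psi,\chi_*(\zeta)\Psi\rangle\quad(\zeta\in\g).
\end{equation}
In the temporal gauge $\omega(\partial_t)=0$, the equations reduce to a semilinear symmetric hyperbolic system which propagates the constraint \cite[\S6.1]{BS}. The lapse is removed by a conformal change, and the potential only contributes a term of order zero. We use the following standard consequences.

\begin{prop}\label{prop:local}
Let $O'\subset\Sigma$ be open and let $K\subset O'$ be compact.
\begin{enumerate}
\item Smooth data on $O'$ satisfying \eqref{eq:gauss} are attained near $K$ by a smooth triplet in temporal gauge on $[0,T]\times K'$, where $K'$ is a neighbourhood of $K$. The time $T>0$ is uniform for data in a bounded subset of $C^\infty(O')$.
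\item Two smooth triplets in temporal gauge with the same data on $O'$ agree in the future domain of dependence of $O'$, for as long as both exist there.
\end{enumerate}
\end{prop}

\section{An abelian sector of the Standard Model}\label{sec:abelian}

\subsection{Four weights}

Write the elements of the diagonal Cartan subalgebra $\mathfrak t\subset\g$ as
\[
\big(i\diag(c_1,c_2,c_3),\ i\diag(b,-b),\ iq\big),\qquad c_1+c_2+c_3=0 .
\]
In a single generation choose the following unit vectors $v_a$, on which $\mathfrak t$ acts by $iw_a$:
\[
\begin{array}{lll}
v_1=e_1\otimes e_1\in(\mathbf 3,\mathbf 2)_1,&\quad& w_1=c_1+b+q,\\
v_2=e_2\otimes e_2\in(\mathbf 3,\mathbf 2)_1,&& w_2=c_2-b+q,\\
v_3=e_3\in(\mathbf 3,\mathbf 1)_4,&& w_3=c_3+4q,\\
v_4\in(\mathbf 1,\mathbf 1)_{-6},&& w_4=-6q .
\end{array}
\]
The weights satisfy $w_1+w_2+w_3+w_4=0$. Up to a factor this is their only linear relation: the colour part forces the first three coefficients to agree, and the hypercharge then determines the fourth. Let $\xi_a\in\mathfrak t$ be dual to $w_a$ with respect to the given inner product, and let $f_1,f_2,f_3$ be an orthonormal basis of the generation space.

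\begin{lem}\label{lem:weights}
For every choice of gauge couplings and Yukawa map, the following hold.
\begin{enumerate}
\item $\langle v_a,\chi_*(\zeta)v_b\rangle=i\delta_{ab}\langle\xi_a,\zeta\rangle$ for all $\zeta\in\g$.
\item $\langle v_a\otimes f_k,\Y_w(v_b\otimes f_l)\rangle=0$ for all $w\in W$ and all $a,b,k,l$.
\item There are $\xi\in\mathfrak t$ and positive numbers $m_{ak}$ such that
\begin{equation}\label{eq:m}
w_1(\xi)=w_2(\xi)=-1,\qquad w_3(\xi)=w_4(\xi)=1,\qquad \frac12\sum_{a=1}^4m_{ak}\,\xi_a=\kappa_k\,\xi\quad(k=1,2,3).
\end{equation}
These identities persist when a common constant is added to all $m_{ak}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $a\ne b$ and $\{a,b\}\neq\{1,2\}$, the two vectors lie in different irreducible summands. The vectors $v_1$ and $v_2$ are orthogonal in both tensor factors, while $\chi_*(\zeta)$ is a sum of operators each acting on at most one factor. This settles $a\neq b$. The functional $\zeta\mapsto-i\langle v_a,\chi_*(\zeta)v_a\rangle$ is invariant under the maximal torus, so its dual vector lies in $\mathfrak t$. Its restriction to $\mathfrak t$ is $w_a$, so that vector is $\xi_a$.

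(ii) Since $\SU(3)$ acts trivially on $W$, each $\Y_w$ commutes with $\SU(3)$ and preserves colour weights. The colour weights $c_1,c_2,c_3,0$ of the four vectors are distinct, which settles $a\ne b$. For $a=b$ use $\Y_wV_\pm\subset V_\mp$.

(iii) The span of the $\xi_a$ is three-dimensional. On this span, the map $\zeta\mapsto(w_a(\zeta))_a$ is injective and takes values in the hyperplane of $\R^4$ where the coordinates add up to zero. It is therefore onto this hyperplane, which contains $(-1,-1,1,1)$. This gives $\xi=\sum_a t_a\xi_a$ with the required charges. Since $\sum_a\xi_a=0$, we may take $m_{ak}=2\kappa_kt_a+L$ for any large $L$.
\end{proof}

Both $\xi$ and $m_{ak}$ depend on the gauge couplings. The charges in \eqref{eq:m} do not, and this is why one abelian system serves for all couplings.

\subsection{The reduction}

\begin{prop}\label{prop:embed}
Let $(A,\psi_k)$ solve \eqref{eq:red} on an open subset of $M$ over which $P$ is trivialized. Put $\psi_{ak}=\psi_k^c$ for $a=1,2$ and $\psi_{ak}=\psi_k$ for $a=3,4$. Then
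\begin{equation}\label{eq:ansatz}
\omega=A\,\xi,\qquad\Phi=0,\qquad\Psi=\sum_{a=1}^4\sum_{k=1}^3\sqrt{m_{ak}}\;\psi_{ak}\otimes v_a\otimes f_k
\end{equation}
is a triplet.
\end{prop}

\begin{proof}
The chiralities are the required ones, because $v_1,v_2$ are doublets and $v_3,v_4$ are singlets of $\SU(2)$. On the $(a,k)$ component, $\dirac_\omega$ acts as $\dirac_{w_a(\xi)A}$. Since $\Y_0=0$, equation \eqref{eq:D} follows from \eqref{eq:conj} and \eqref{eq:m}.

The element $-1\in\SU(2)$ acts on $W$ as $-1$. Hence $U$ is even and its gradient vanishes at $\Phi=0$. The Yukawa source vanishes by Lemma \ref{lem:weights}(ii). This proves \eqref{eq:H}.

Finally, Lemma \ref{lem:weights}(i) and the orthogonality of the $f_k$ remove all cross terms from the fermion current. By \eqref{eq:conj}, \eqref{eq:m} and \eqref{eq:red},
\[
\tfrac12\Im\langle\mathrm{Id}\cdot\Psi\otimes\chi_*\Psi\rangle=\frac12\sum_{a,k}m_{ak}\,j(\psi_k)\,\xi_a=\sum_k\kappa_k\,j(\psi_k)\,\xi=(\dd^*\dd A)\,\xi=\dd_\omega^*F_\omega .
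\]
This is \eqref{eq:YM}.
\end{proof}

\section{A static solution}\label{sec:static}

In this section Minkowski space has coordinates $(s,y)$. The operators $\nabla$, $\Delta$, $\curl$ and $\star_3$ are those of Euclidean $\R^3$.

\subsection{The Hopf frame}\label{sec:frame}

Set
\[
\Omega=\frac{2}{1+|y|^2},\qquad R=\frac{1+iy\cdot\sigma}{\sqrt{1+|y|^2}}\in\SU(2),\qquad Z=R^2=Z_0+iZ_a\sigma_a ,
\]
so that $Z_0=\Omega-1$ and $Z_a=\Omega y_a$. Differentiating $Z=(1+iy\cdot\sigma)(1-iy\cdot\sigma)^{-1}$ gives $\dd Z=\Omega R(i\sigma\cdot\dd y)R$. Hence the real one-forms $\theta^a$ defined by $Z^{-1}\dd Z=i\sigma_a\theta^a$ satisfy
\begin{equation}\label{eq:frame}
\sigma_a\theta^a=\Omega\,R^\dagger(\sigma\cdot\dd y)R .
\end{equation}
In particular, $\Omega^{-1}\theta^a$ is a positively oriented orthonormal coframe. Let $X_a$ be the vector fields dual to $\theta^a$. The definition of $\theta^a$ and the Maurer--Cartan equation give
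\begin{equation}\label{eq:MC}
X_aZ^{-1}=-i\sigma_aZ^{-1},\qquad\dd\Omega=-Z_a\theta^a,\qquad\dd\theta^3=2\,\theta^1\wedge\theta^2 .
\end{equation}

\begin{lem}\label{lem:frame}
Let $\psi=\Omega R\varphi$ be a spinor of negative chirality, where $\varphi:\R^3\to\C^2$. Then
\[
-i\sigma\cdot\nabla\psi=\Omega^2R\big(\tfrac32-i\sigma_aX_a\big)\varphi,\qquad
j(\psi)=\Omega^2|\varphi|^2\,\dd s-\Omega\,(\varphi^\dagger\sigma_a\varphi)\,\theta^a .
\]
Furthermore,
\[
\Delta\Omega=-\Omega^2(1+2Z_0),\qquad\curl\curl\theta^3=\Omega\big(-2Z_2\theta^1+2Z_1\theta^2+4(1+Z_0)\theta^3\big).
\]
\end{lem}

\begin{proof}
Using $\sigma\cdot\nabla(1+iy\cdot\sigma)=3i$, we compute
\[
-i\sigma\cdot\nabla\,\frac{1+iy\cdot\sigma}{(1+|y|^2)^{3/2}}=\frac{3(1+|y|^2)+3iy\cdot\sigma\,(1+iy\cdot\sigma)}{(1+|y|^2)^{5/2}}=\frac{3(1+iy\cdot\sigma)}{(1+|y|^2)^{5/2}} .
\]
This proves the first formula for constant $\varphi$. By \eqref{eq:frame}, a one-form $\beta=\beta_a\theta^a$ satisfies
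\begin{equation}\label{eq:cliff}
\sigma_j\,\beta(\partial_j)=\Omega\,\beta_a\,R\sigma_aR^\dagger ,
\end{equation}
which accounts for the terms in which $\varphi$ is differentiated. The formula for $j(\psi)$ follows from \eqref{eq:j} and \eqref{eq:frame}.

Next, $\Delta\Omega=4(|y|^2-3)(1+|y|^2)^{-3}$, as claimed. We have $\star_3(\theta^1\wedge\theta^2)=\Omega\theta^3$ and its cyclic permutations. Hence \eqref{eq:MC} gives $\curl\theta^3=2\Omega\theta^3$, and
\[
\curl\curl\theta^3=4\Omega^2\theta^3+2\star_3(\dd\Omega\wedge\theta^3)=4\Omega^2\theta^3+2\Omega(Z_1\theta^2-Z_2\theta^1).\qedhere
\]
\end{proof}

\subsection{The solution}

Let $C=\diag(2,-1)$, let $e_1,e_2$ be the standard basis of $\C^2$, and define
\begin{equation}\label{eq:phi}
\varphi_1(Z)=CZ^{-1}e_1-e_1,\qquad\varphi_2(Z)=CZ^{-1}e_2,\qquad\varphi_3(Z)=e_1 .
\end{equation}

\begin{prop}\label{prop:static}
The fields
\[
A^{\rm st}=-3\Omega\,\dd s+\tfrac32\theta^3,\qquad\psi^{\rm st}_k=\Omega R\,\varphi_k(Z)
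\]
solve \eqref{eq:red} on Minkowski space. The spinors are square integrable on $\R^3$, and
\begin{equation}\label{eq:neutral}
\sum_k\kappa_k\Vert\psi_k^{\rm st}\Vert_{L^2}^2=0 .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:frame} and \eqref{eq:cliff}, equation \eqref{eq:weyl} for $\psi_-=\Omega R\varphi$ is equivalent to
\[
-i\sigma_aX_a\varphi+\tfrac32(\sigma_3-1)\varphi=0 .
\]
The constant $e_1$ is a solution. So are both columns of $CZ^{-1}$. Indeed, \eqref{eq:MC} gives $-i\sigma_aX_a(CZ^{-1})=-\sigma_aC\sigma_aZ^{-1}$, and
\[
-\sigma_aC\sigma_a=C-2\tr C=\diag(0,-3),\qquad\tfrac32(\sigma_3-1)C=\diag(0,3).
\]
This proves the three Dirac equations.

For the Maxwell equation, put $[\varphi,\varphi']=\Re(\varphi^\dagger\varphi';\,\varphi^\dagger\sigma_1\varphi',\varphi^\dagger\sigma_2\varphi',\varphi^\dagger\sigma_3\varphi')$ and $[\varphi]=[\varphi,\varphi]$. Let $u_l=CZ^{-1}e_l$. Since $Z$ is unitary, $u_1u_1^\dagger+u_2u_2^\dagger=\diag(4,1)$. Also $u_1=(2Z_0-2iZ_3,\,-Z_2+iZ_1)^{\mathsf T}$. Therefore
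\[
[e_1]=(1;0,0,1),\qquad[u_1]+[u_2]=(5;0,0,3),\qquad[e_1,u_1]=(2Z_0;-Z_2,Z_1,2Z_0),
\]
and
\[
\sum_k\kappa_k[\varphi_k]=\tfrac32\big((6;0,0,4)-2[e_1,u_1]\big)-12\,(1;0,0,1)=-(3+6Z_0;\,-3Z_2,\,3Z_1,\,6+6Z_0).
\]
By Lemma \ref{lem:frame},
\begin{align*}
\sum_k\kappa_kj(\psi^{\rm st}_k)&=-\Omega^2(3+6Z_0)\,\dd s+\Omega\big(-3Z_2\theta^1+3Z_1\theta^2+(6+6Z_0)\theta^3\big)\\
&=3\Delta\Omega\,\dd s+\tfrac32\curl\curl\theta^3 .
\end{align*}
This equals $\dd^*\dd A^{\rm st}$, because a static form $A_0\dd s+\beta$ with spatial part $\beta$ satisfies $\dd^*\dd(A_0\dd s+\beta)=-\Delta A_0\,\dd s+\curl\curl\beta$.

Finally, $|\psi^{\rm st}_k|\lesssim\Omega\in L^2(\R^3)$. The sum in \eqref{eq:neutral} equals $3\int\Delta\Omega$, which vanishes since $\nabla\Omega=O(|y|^{-3})$.
\end{proof}

Proposition \ref{prop:embed} turns this solution into a smooth static triplet. Its spinor is the profile $\Psi_{\rm st}$ of Theorem \ref{thm:explicit}.

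\section{Solutions with a point singularity}\label{sec:singular}

\subsection{Two conformal maps}

We map two spacetimes to the Minkowski space of \S\ref{sec:static}. In both cases the map has the form
\begin{equation}\label{eq:map}
s=-t/\delta,\qquad y=x/\delta ,
\end{equation}
for suitable functions $t$, $x$ and $\delta$. On $\{\delta\ne0\}$ it satisfies \eqref{eq:dY} with $\det S=\pm\delta$.

\emph{Minkowski space.} Let $(t,x)$ be the standard coordinates, and put
\[
\delta=t^2-|x|^2,\qquad S=t+x\cdot\sigma .
\]
Then \eqref{eq:map} says $Y=-S^{-1}$. Hence $\dd Y=S^{-1}\dd S\,S^{-1}$, which is \eqref{eq:dY}.

\emph{The Einstein cylinder.} Write the points of $\R\times\SU(2)$ as $(\tau,z)$, with $z=z_0+iz_a\sigma_a$. Use the orthonormal coframe given by $\vartheta^0=\dd\tau$ and $z^{-1}\dd z=i\sigma_a\vartheta^a$. Put
\[
t=\sin\tau,\qquad x=(z_1,z_2,z_3),\qquad\delta=z_0-\cos\tau,\qquad S=\tfrac1{\sqrt2}\big(e^{i\tau/2}-e^{-i\tau/2}z^{-1}\big),
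\]
so that $\det S=-\delta$. The unitary matrix $u=e^{i\tau}z$ satisfies $(1-u)^{-1}=(z^{-1}-e^{-i\tau})/(2\delta)$. Thus \eqref{eq:map} says $Y=2i(1-u)^{-1}-i$. Since $\dd u=iu(\vartheta^0+\sigma_a\vartheta^a)$, we obtain
\[
\dd Y=2(1-u^\dagger)^{-1}(\vartheta^0+\sigma_a\vartheta^a)(1-u)^{-1},
\]
which is again \eqref{eq:dY}.

\begin{prop}\label{prop:explicit}
In either case let $\cN=\delta^2+|x|^2$ and $Z=(\delta+ix\cdot\sigma)^2/\cN$, and define $\theta^a$ by $Z^{-1}\dd Z=i\sigma_a\theta^a$. Then
\begin{equation}\label{eq:explicit}
A=6\,\frac{\delta\,\dd t-t\,\dd\delta}{\cN}+\frac32\,\theta^3,\qquad
\psi_k=\frac{2\,S(\delta+ix\cdot\sigma)}{\cN^{3/2}}\,\varphi_k(Z)
\end{equation}
is a real analytic solution of \eqref{eq:red} on $\{\cN>0\}$. At the points of this set where $x=0$,
\begin{equation}\label{eq:axis}
|\dd A|^2=144\,\delta^{-4},\qquad|\psi_k|^2=4\,|\delta|^{-3}.
\end{equation}
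\end{prop}

\begin{proof}
Under \eqref{eq:map} we have
\[
\Omega=\frac{2\delta^2}{\cN},\qquad R=\sgn(\delta)\,\frac{\delta+ix\cdot\sigma}{\sqrt\cN},\qquad\Omega\,\dd s=-2\,\frac{\delta\,\dd t-t\,\dd\delta}{\cN}.
\]
On $\{\delta\ne0\}$, the fields \eqref{eq:explicit} are therefore those given by Lemma \ref{lem:conf} and Proposition \ref{prop:static}, with the spinors multiplied by the locally constant sign $\sgn\delta$. So they solve \eqref{eq:red} on this dense set. The expressions \eqref{eq:explicit} are analytic wherever $\cN>0$, and the equations extend across $\{\delta=0\}$ by continuity.

At $y=0$ we have $\dd A^{\rm st}=12\,\dd y^1\wedge\dd y^2$ and $|\psi_k^{\rm st}|=2$. The conformal factor is $|\delta|$, and $S$ is a scalar matrix when $x=0$. This gives \eqref{eq:axis}.
\end{proof}

On Minkowski space, $\cN$ vanishes only at the origin. On the cylinder it vanishes exactly at the points $(l\pi,(-1)^l)$ with $l\in\mathbb Z$.

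\subsection{The light cone of the singularity}

We now work on Minkowski space. Let $\mathcal C=\{\delta=0\}\setminus\{0\}$ be the light cone without its vertex, and put $\varrho=t^2+|x|$.

\begin{lem}\label{lem:cone}
The solution \eqref{eq:explicit} has the following properties.
\begin{enumerate}
\item For $|t|,|x|\le1$,
\[
|A|\lesssim\varrho^{-1},\qquad|\dd A|\lesssim\varrho^{-2},\qquad|\psi_k|\lesssim(|t|+|x|)\varrho^{-2}\lesssim\varrho^{-3/2},
\]
in Euclidean norms. Also $|\psi_k|=O(|x|^{-3})$ as $|x|\to\infty$, locally uniformly in $t$.
\item The pullbacks of $A$ and $\star\dd A$ to $\mathcal C$ vanish.
\item On $\mathcal C$ we have $\dd\delta\cdot\psi_k=0$. In particular, $j(\psi_k)$ has no flux through $\mathcal C$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $|t|,|x|\le1$. If $|x|^2\le t^2/2$, then $\cN\ge t^4/4+|x|^2$. Otherwise $t^4\le4|x|^2$ and $\cN\geq|x|^2$. In both cases $\cN\ge\varrho^2/10$.

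The matrix $Z$ is a smooth function of $(\delta,x)\ne0$, homogeneous of degree zero. Hence $|\theta^a|\lesssim\cN^{-1/2}$. We also have $|\delta|+|t||\dd\delta|\lesssim\varrho$ and $|\dd\cN|\lesssim\cN^{1/2}$. Together with $\dd\theta^3=2\theta^1\wedge\theta^2$, this gives the bounds for $A$ and $\dd A$. Both bounds for $\psi_k$ follow from $|\psi_k|\lesssim(|t|+|x|)/\cN$, which holds everywhere.

(ii) Work on a compact set not containing the origin, and pull back to the level set $\{\delta=\varepsilon\}$. Since $Z+1=2\delta(\delta+ix\cdot\sigma)/\cN$, the pullbacks of $\theta^a$ are $O(\varepsilon)$. So is the pullback of $\Omega\,\dd s$, and hence that of $A$.

The Hodge star on two-forms is conformally invariant, and $\dd A^{\rm st}=-3\,\dd\Omega\wedge\dd s+3\,\theta^1\wedge\theta^2$. So $\star\dd A$ is a combination with constant coefficients of
\[
\Omega\,\dd s\wedge\theta^3\qquad\text{and}\qquad\star_3\dd\Omega=-\big(y_1\theta^2\wedge\theta^3+y_2\theta^3\wedge\theta^1+y_3\theta^1\wedge\theta^2\big).
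\]
As $y=O(\varepsilon^{-1})$, both pull back to $O(\varepsilon)$. The forms $A$ and $\star\dd A$ are smooth near $\mathcal C$, and $\dd\delta\neq0$ there, so we may let $\varepsilon\to0$.

(iii) The symbol of $\partial_t+\sigma\cdot\nabla$ at $\dd\delta$ is $2(t-x\cdot\sigma)$, and $(t-x\cdot\sigma)S=\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:explicit}}

On Minkowski space, apply Proposition \ref{prop:embed} to \eqref{eq:explicit}. Along $x=0$ we have $\delta=t^2$, so \eqref{eq:axis} gives
\begin{equation}\label{eq:exact}
|F_\omega|^2(t,0)=144\,|\xi|^2\,t^{-8},\qquad\Vert\Psi\Vert^2(t,0)=4\,t^{-6}\sum_{a,k}m_{ak} .
\end{equation}

De Sitter space is conformal to an open slab of length $\pi$ in the Einstein cylinder. After an isometry of the cylinder we may assume that $p=(0,1)$. The slab then contains no other zero of $\cN$. Rescale \eqref{eq:explicit} to the de Sitter metric and apply Proposition \ref{prop:embed}. Along $z=1$ we have $\delta=1-\cos\tau\asymp\tau^2$, so \eqref{eq:rates} follows from \eqref{eq:axis}.

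It remains to prove the two statements on concentration. From \eqref{eq:explicit},
\[
\sgn(t)\,|t|^3\psi_k(t,t^2y)\to\psi^{\rm st}_k(y)\qquad\text{as }t\to0
\]
for every $y$. For $|y|<1/|t|$, Lemma \ref{lem:cone}(i) bounds the left side by a multiple of $(1+|y|)^{-2}$. Dominated convergence gives \eqref{eq:profile}.

The current $j(\psi_k)$ is conserved and has no flux through $\mathcal C$. So $\int_{|x|<|t|}|\psi_k|^2\,\dd x$ is constant for $t<0$ and for $t>0$. By the convergence just proved, both constants equal $\Vert\psi_k^{\rm st}\Vert_{L^2}^2$. The particle number of species $a$ inside the cone is therefore
\begin{equation}\label{eq:n}
n_a=\sum_km_{ak}\Vert\psi_k^{\rm st}\Vert^2_{L^2}>0 .
\end{equation}
By \eqref{eq:m} and \eqref{eq:neutral}, $\sum_an_a\xi_a=0$. Since the $\xi_a$ satisfy only one relation, all four $n_a$ have the same value $n$. Thus $\mathcal B=\frac13(n_1+n_2+n_3)=n$ and $\mathcal L=n_4=n$. \qed

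\section{Gluing of initial data}\label{sec:gluing}

To localize the singular solution we must interpolate between two solutions of the constraint. This is always possible, because the fermions of the model can carry any charge density.

\begin{lem}\label{lem:density}
Let $D\subset\Sigma$ be an open set over which $P$ and the spinor bundle are trivialized. For every $e\in C_c^\infty(D,\g)$ there is a smooth $\Psi$ with compact support in $D$ and $\mu(\Psi)=e$.
\end{lem}

\begin{proof}
Let $V^{(1)},\dots,V^{(5)}$ be the irreducible summands of one generation, and let $\chi_1$ be the representation of $\g$ on their sum. It is faithful. It is also traceless, since the hypercharges add up to $6-6+12-6-6=0$.

Use a spin frame with $e_0=\nu$. Then $\Psi$ takes values in $\bigoplus_rV^{(r)}\otimes\C^6$, where $\C^6$ combines spin and generation, and $\langle\nu\cdot\Psi,\Psi'\rangle$ is the standard Hermitian product. Define $\eta\in C_c^\infty(D,\g)$ by
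\[
\tfrac12\tr\big(\chi_1(\eta)^\dagger\chi_1(\zeta)\big)=\langle e,\zeta\rangle\qquad\text{for all }\zeta\in\g .
\]
For a large constant $L$, the Hermitian matrix $\Gamma=L-i\chi_1(\eta)$ is positive everywhere. It preserves each $V^{(r)}$.

Let $(b^r_l)_l$ be an orthonormal basis of $V^{(r)}$, and let $(c_l)_l$ be one of $\C^6$. As $\dim V^{(r)}\le6$, we can set $\Psi'=\sum_{r,l}\Gamma^{1/2}b_l^r\otimes c_l$. Then
\[
\langle\nu\cdot\Psi',\chi_*(\zeta)\Psi'\rangle=\tr(\Gamma\chi_1(\zeta))=2i\langle e,\zeta\rangle ,
\]
so $\mu(\Psi')=e$. Multiply $\Psi'$ by a function in $C_c^\infty(D)$ which equals one on the support of $e$.
\end{proof}

\begin{prop}\label{prop:glue}
Let two smooth sets of data satisfying \eqref{eq:gauss} be given on a shell $\{r_1\le r\le r_2\}$ in a coordinate ball of $\Sigma$. Then there are smooth data on the shell which satisfy \eqref{eq:gauss}, equal the first set near $r=r_1$, and equal the second set near $r=r_2$. If the given data range over a bounded set in $C^\infty$, the new data can be chosen to do so too.
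\end{prop}

\begin{proof}
Fix $r_1<r_1'<r_2'<r_2$. Regard $E$ as a vector field, and split it as $E^r\partial_r+E^\parallel$ with $E^\parallel$ tangent to the spheres. Using cutoff functions, choose $\alpha,\Phi,\dot\Phi,E^\parallel$ and a spinor $\Psi^0$ which agree with the given data near the respective ends. Arrange that $\Psi^0=0$ for $r_1'\le r\le r_2'$.

With these fields fixed, \eqref{eq:gauss} is a linear ordinary differential equation for $E^r$ along the radial lines. Solve it once from $r=r_1$ and once from $r=r_2$, starting from the given values. By uniqueness, each solution agrees with the given field near its starting sphere. Interpolate between the two solutions within a compact subinterval of $(r_1',r_2')$.

The error $e=\operatorname{div}_\alpha E+\Re\langle\dot\Phi,\rho_*\Phi\rangle-\mu(\Psi^0)$ now has compact support in $D=\{r_1'<r<r_2'\}$. Let $\Psi^1$ be given by Lemma \ref{lem:density}. Since $\Psi^0=0$ on $D$, the spinor $\Psi=\Psi^0+\Psi^1$ satisfies $\mu(\Psi)=\mu(\Psi^0)+e$, which is \eqref{eq:gauss}. For a bounded family of data, all cutoff functions and the constant $L$ can be kept fixed.
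\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}

Take a conformally flat chart around $p_0$ which preserves orientation and time orientation. Choose concentric coordinate balls $B_1\Subset\dots\Subset B_8\Subset O$ in $\Sigma$ about $p_0$. Make them so small that $[0,T_1]\times\overline{B_8}$ lies in the chart for some $T_1\in(0,T^\circ]$. Trivialize $P$ over this set so that $\omega^\circ$ is in temporal gauge.

Let $\mathcal K$ be a compact neighbourhood of $p_0$ in $[0,T_1]\times B_1$. For $p\in\mathcal K$, translate the Minkowski solution \eqref{eq:explicit} in the chart so that its singularity is at $p$. Rescale it to the metric $h$ and apply Proposition \ref{prop:embed}. This gives a triplet $\cS_p$, smooth away from $p$. By \eqref{eq:exact}, it satisfies \eqref{eq:rates} along the time axis of the chart through $p$.

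Let $\beta$ be a smooth function on $\Sigma$ which vanishes near the projection of $\mathcal K$ and equals one outside $B_1$. The gauge transformation with values in $\exp(\R\xi)$ which replaces $A$ by
\[
A-\dd\Big(\beta\int_0^tA(\partial_t)\,\dd t'\Big)
\]
is smooth. It puts $\cS_p$ in temporal gauge outside $[0,T_1]\times B_1$. We keep the name $\cS_p$.

Apply Proposition \ref{prop:glue} on $\overline{B_5}\setminus B_4$. We obtain data on $B_8\setminus\overline{B_1}$ which satisfy the constraint, equal those of $\cS_p$ inside $B_4$, and equal those of the background outside $B_5$. They remain bounded in $C^\infty(B_8\setminus\overline{B_1})$ as $p$ ranges over $\mathcal K$, because the singularity stays away from this region.

By Proposition \ref{prop:local}(i), these data have a smooth development on $[0,T]\times(B_7\setminus\overline{B_2})$, with $T\in(0,T_1]$ independent of $p$. Decrease $T$, again independently of $p$, so that
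\begin{itemize}
\item $[0,T]\times(B_3\setminus\overline{B_2})$ lies in the domain of dependence of $B_4\setminus\overline{B_1}$, and
\item $[0,T]\times(B_7\setminus\overline{B_6})$ lies in the domain of dependence of $B_8\setminus\overline{B_5}$.
\end{itemize}
By Proposition \ref{prop:local}(ii), the development equals $\cS_p$ on the first of these sets and the background on the second.

Now fix $p\in\mathcal K$ with $0<t(p)<T$. Use $\cS_p$ over $B_3$, the development over $B_7\setminus\overline{B_2}$, and the background outside $\overline{B_6}$. The three pieces agree on their overlaps. They define a smooth triplet on $([0,T]\times\Sigma)\setminus\{p\}$ with properties (i) and (ii).

Any smooth triplet with the same data is gauge equivalent to this one for $t<t(p)$, by Proposition \ref{prop:local}(ii). Its invariant $|F_\omega|^2$ is therefore unbounded near $p$, and it cannot be smooth on $[0,t(p)]\times\Sigma$. \qed

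\subsection{Proof of Theorem \ref{thm:weak}}

Let $\cS$ be the Minkowski triplet of Theorem \ref{thm:explicit}. For $\ell>0$ and $c\ge0$, let $\cS_{\ell,c}$ be the triplet obtained from \eqref{eq:explicit} by the dilation
\[
(A_\mu,\psi_k)\longmapsto\big(\ell A_\mu(\ell\,\cdot),\ \ell^{3/2}\psi_k(\ell\,\cdot)\big)
\]
and by using $m_{ak}+c$ in place of $m_{ak}$ in \eqref{eq:ansatz}. Thus $\cS=\cS_{1,0}$. Let $H$ be the indicator function of $\{t>|x|\}$. We claim that
\begin{equation}\label{eq:cut}
(1-H)\,\cS'+H\,\cS''
\end{equation}
is a weak solution whenever each of $\cS'$ and $\cS''$ is zero or one of the $\cS_{\ell,c}$.

The connection takes values in $\R\xi$, so all brackets vanish. The Higgs equation holds pointwise by Lemma \ref{lem:weights}(ii). Away from the origin, Lemma \ref{lem:cone}(ii) and (iii) give the distributional identities
\[
\dd(HA)=H\,\dd A,\qquad\dd(H\star\dd A)=H\,\dd{\star}\dd A,\qquad\dirac(H\psi_k)=H\,\dirac\psi_k .
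\]
The same identities hold for the dilated fields, for the conjugate spinors, and with $1-H$ in place of $H$. The two pieces of \eqref{eq:cut} have disjoint supports up to a null set. So the equations hold on $\R^{1+3}\setminus\{0\}$.

The functions $\varrho^{-2}$ and $\varrho^{-3}$ are locally integrable on $\R^{1+3}$. By Lemma \ref{lem:cone}(i), all products in the equations and in the definition of a weak solution are therefore locally integrable. Now cut off a test function on the Euclidean ball $D_\varepsilon\subset\R^4$ of radius $\varepsilon$ about the origin. The derivatives of the cutoff produce errors of size at most
\[
\varepsilon^{-1}\int_{D_\varepsilon}\Big(|A|+|\dd A|+\sum_k|\psi_k|\Big)\lesssim\varepsilon^{-1}\int_{D_\varepsilon}|x|^{-2}\lesssim\varepsilon .
\]
So the equations hold across the origin, and the distributional curvature is the pointwise one.

In the exterior region $\{|x|>|t|\}$, Lemma \ref{lem:cone}(i) gives $|\psi_k|\lesssim|x|^{-1}$ near the origin and $|\psi_k|=O(|x|^{-3})$ at infinity. There is no flux through $\mathcal C$. Hence $\int_{|x|>|t|}|\psi_k|^2\,\dd x$ is finite and constant on all of $\R$. The interior integrals are constant for $t<0$ and for $t>0$. Thus $\Psi\in L^\infty_tL^2_x$, and the claim is proved.

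Take $\cS'=\cS$. Then $\mathcal B$ and $\mathcal L$ are constant for $t<0$ and for $t>0$, and their jumps are determined by the interior of the cone.
\begin{itemize}
\item For $\cS''=\cS_{\ell,0}$ there is no jump, since dilations preserve the $L^2$ norm. The value $\ell=1$ gives $\cS$ itself. For $t>0$ we have $|F_\omega|^2(t,0)=144\,|\xi|^2\ell^{-4}t^{-8}$, so different values of $\ell$ give inequivalent solutions.
\item For $\cS''=0$ both numbers jump by $-n$.
\item For $\cS''=\cS_{1,c}$, formula \eqref{eq:n} shows that both jump by $c\sum_k\Vert\psi_k^{\rm st}\Vert_{L^2}^2$, which takes every positive value.
\end{itemize}
Finally, $\cS'=0$ and $\cS''=\cS$ give a nonzero weak solution which vanishes for $t<0$. \qed

\end{document}
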